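\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{question}[thm]{Question}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\coker}{\mathrm{coker}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
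\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title[Small components and rigid algebras]{Small components and rigid algebras\\ in three variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fitting ideal $\Fitt_{3d-1}$ of the cotangent sheaf of $\Hilb_d(\AA^3)$ is zero, nilpotents included. It is one of several identities satisfied by three commuting matrices over any commutative $\QQ$-algebra. We deduce that a component along which the Hilbert scheme is generically a complete intersection, reduced or not, has dimension at least $3d$, and that every non-reduced positively graded finite algebra in three variables deforms to non-isomorphic algebras. The proof realizes families of finite modules on $\AA^3$ as arcs on a Cohen--Macaulay variety built from Hilbert schemes of the plane.
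\end{abstract}

\maketitle

\section{Introduction}

The smoothable component of the Hilbert scheme $\Hilb_d(\AA^n)$ is rational of dimension $nd$. For large $n$, the other components behave very differently. Farkas, Pandharipande and Sammartano \cite{FPS} found irrational ones for $n\geq 12$, using the TNT frames of \cite{JPath}, and singled out $n=3$ as the case of greatest interest.

In dimension three, even the coarsest invariants of the components are hard to reach. Non-smoothable components exist \cite{Iar}, but none is described in the literature; see \cite{Siv}. They are suspected to be generically non-reduced, as some components are for $n=4$ \cite{JFour}. On such a component, a lower bound for tangent spaces says nothing about the dimension.

For $n\geq 4$ there are \emph{small} components, of dimension less than $nd$ \cite{IE,CEVV,SatSt}. The following is the first half of \cite[Problem IV]{JOpen}.

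\begin{problem}\label{ProblemSmall}
\emph{Does $\Hilb_d(\AA^3)$ have a component of dimension less than $3d$?}
\end{problem}

The extreme case is the classical problem of rigidity. Call a finite algebra $A=\CC[x,y,z]/I$ \emph{geometrically rigid} if the subschemes isomorphic to $\operatorname{Spec}A$ are dense in a component of the Hilbert scheme. This is much weaker than the vanishing of $T^1(A)$, since $A$ may have many obstructed first-order deformations.

\begin{problem}\label{ProblemRigid}
\emph{Can a non-reduced finite algebra in three variables be geometrically rigid?}
\end{problem}

Our main result, Theorem \ref{MainTheorem}, gives
\begin{equation}\label{EqIntro}
\Fitt_{3d-1}\big(\Omega_{\Hilb_d(\AA^3)}\big)=0
\end{equation}
in characteristic $0$, as an equality of ideal sheaves. At closed points, \eqref{EqIntro} only says that tangent spaces have dimension at least $3d$. Its force lies in the nilpotents. For instance, $\operatorname{Spec}\CC[u]/(u^2)$ has a one-dimensional tangent space, but $\Fitt_0(\Omega)=(u)\neq0$ reveals that its dimension is $0$.

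In this way we obtain a negative answer to Problem \ref{ProblemSmall} for all components along which the Hilbert scheme is generically a complete intersection (Corollary \ref{CorLci}). We also obtain a negative answer to Problem \ref{ProblemRigid} for all positively graded algebras (Corollary \ref{CorRigid}). Neither problem is settled here in full generality, and we do not address the rationality question of \cite{FPS}.

The main theorem holds for modules as well. For three commuting $d\times d$ matrices over any commutative $\QQ$-algebra $R$, it shows that any $d+1$ polynomials in these matrices have exterior product zero. When $R$ is a field, this is the inequality asked for in the Gerstenhaber problem \cite{Ger}; the best bound we know of in the literature has $2d-2$ in place of $d$ \cite{LLSZ,LSZ}. For two matrices, the statement over rings follows from the one over fields, because the commuting scheme is reduced \cite{SY}. No such reduction is available for three.

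In Section \ref{SectionUnion}, we show that the closure of the graph of the union map between Hilbert schemes of the plane is Cohen--Macaulay. The proof adapts the kernel construction of Bridgeland, King and Reid \cite{BKR} and rests on Haiman's theorems \cite{Hai1,Hai2}. In Section \ref{SectionArcs}, we slice $\AA^3$ by the planes $z=\mathrm{const}$ and write a family of finite modules as the cokernel of a pair in the sense of \cite{PT}. This produces an arc on a Cohen--Macaulay variety, where identities can be checked in codimension one. Section \ref{SectionApplications} contains the applications.

The number $3$ thus arises as $2+1$, and it cannot be increased. The scheme $\Hilb_8(\AA^4)$ has a generically smooth component of dimension $25<32$ \cite{IE,CEVV}, and four commuting $4\times4$ matrices can generate an algebra of dimension $5$.

\section{Preliminaries}

Schemes are over $\CC$ unless stated otherwise. For a commutative ring $R$, put $S_R=R[x,y,z]$. Let $\Quot^N_d$ be the scheme, defined over $\QQ$, whose $R$-points are the quotients $M=S_R^N/K$ that are locally free of rank $d$ over $R$. Then $\Quot^1_d=\Hilb_d(\AA^3)$. The scheme $\Comm_d\subseteq\gl_d^3$ of commuting triples is the open subscheme of $\Quot^d_d$ where the $d$ generators form an $R$-basis.

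Write $M^\vee=\Hom_R(M,R)$. For every $R$-module $T$, the deformations of the quotient $M$ over $R\oplus T$ are
$$\Hom_{S_R}(K,M\otimes_RT)=\Hom_R(K\otimes_{S_R}M^\vee,T).$$
Hence the cotangent sheaf of $\Quot^N_d$ pulls back to $K\otimes_{S_R}M^\vee$.

If an $R$-module $G$ is presented by a matrix with $t$ rows, then $\Fitt^R_k(G)$ is generated by the minors of size $t-k$, and $\Fitt_{-1}^R(G)=0$. These ideals increase with $k$, commute with base change, and satisfy
\begin{equation}\label{EqSum}
\Fitt_k(G\oplus G')=\sum_{i+j=k}\Fitt_i(G)\,\Fitt_j(G').
\end{equation}
Over a discrete valuation ring, $\Fitt_0(G)$ has valuation equal to the length of $G$. See \cite[Chapter 20]{Eis}.

\begin{lemma}\label{LemmaJacobian}
Let $Z$ be a scheme of finite type over $\CC$, and let $\cC$ be an irreducible component of dimension $e$. If $Z$ is a local complete intersection at a general point of $\cC$, then $\Fitt_e(\Omega_Z)\neq0$.
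\end{lemma}

\begin{proof}
Near a general point $p\in\cC$, the scheme $Z$ is cut out in $\AA^{e+c}$ by functions $f_1,\dots,f_c$. Choose an affine subspace $L$ of dimension $c$ such that $p$ is isolated in $L\cap Z$. In characteristic $0$, the Jacobian determinant of an Artinian local complete intersection generates its socle \cite{SchSt}. So a $c\times c$ minor of $(\partial_jf_i)$ is nonzero in $\cO_{L\cap Z,p}$, and therefore in $\cO_{Z,p}$.
\end{proof}

\begin{lemma}\label{LemmaMonic}
Let $R$ be an Artinian local ring, $\Lambda=R[[z]]$, and $G$ a $\Lambda$-module of finite length. Let $q\in R[z]$ be monic of degree $k$, with nilpotent lower coefficients. If $\Fitt^\Lambda_0(G)\subseteq(q)$, then $\Fitt^R_{k-1}(G)=0$.
\end{lemma}

\begin{proof}
We may assume $k\geq1$. Present $G$ over $R$ by a matrix $H$ with $t\geq k$ rows, and lift the action of $z$ to a $t\times t$ matrix $Z$ over $R$. Then $(\,z\cdot\mathrm{Id}-Z\mid H\,)$ presents $G$ over $R[z]$. It also presents $G$ over $\Lambda$, since $z$ is nilpotent on $G$.

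Consider a maximal minor that uses $k-1$ columns of the first block, indexed by a set $Q$, and $t-k+1$ columns of $H$. It is a polynomial of degree at most $k-1$ lying in $(q)$. Since $1,z,\dots,z^{k-1}$ is an $R$-basis of $\Lambda/(q)$, the minor is zero. Its coefficient of $z^{k-1}$ is, up to sign, the minor of $H$ on the chosen columns and the rows outside $Q$. Thus all minors of $H$ of size $t-k+1$ vanish.
\end{proof}

Let $H_n=\Hilb_n(\AA^2)$, a smooth irreducible variety of dimension $2n$, and let $P_n=\CC[x_1,y_1,\dots,x_n,y_n]$. The \emph{Procesi sheaf} $\cP_n$ is the direct image on $H_n$ of the structure sheaf of the reduced fiber product of $H_n$ and $(\AA^2)^n$ over $\operatorname{Sym}^n\AA^2$. It is an $\fS_n$-equivariant quotient of $\cO_{H_n}\otimes P_n$, with invariants $\cO_{H_n}$. We write $\cP_Y$ for its fiber at $Y$. We use the following results.
\begin{itemize}
\item[(H1)] $\cP_n$ is locally free \cite{Hai1}.
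\item[(H2)] If $Y\in H_r$ and $Y'\in H_n$ are disjoint, then $\cP_{Y\sqcup Y'}$ is induced from the $\fS_r\times\fS_n$-equivariant $P_{r+n}$-module $\cP_Y\otimes\cP_{Y'}$ \cite[Section 3.3]{Hai1}.
\item[(H3)] If $Y\neq Y'$ in $H_n$, then $\Ext^i_{P_n}(\cP_Y,\cP_{Y'})^{\fS_n}=0$ for all $i$. Indeed, $R\Gamma(\cP_n\otimes-)$ is an equivalence from the derived category of $H_n$ to that of $\fS_n$-equivariant $P_n$-modules \cite{Hai2,BKR}.
\item[(B)] The subschemes of length $a\geq1$ supported at a given point of $\AA^2$ form an irreducible variety of dimension $a-1$, whose general member is curvilinear \cite{Bri}.
\end{itemize}

\section{Unions of finite subschemes of the plane}\label{SectionUnion}

Fix $r,n\geq1$ and put $m=r+n$. Let
$$\Gamma\subseteq H_r\times H_n\times H_m$$
be the reduced closure of the set of triples $(Y,Y',Y\sqcup Y')$ with $Y\cap Y'=\emptyset$. It is irreducible of dimension $2m$. Every $(Y,Y',Y'')\in\Gamma$ satisfies $Y,Y'\subseteq Y''$ and the equality of cycles $[Y'']=[Y]+[Y']$.

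\begin{thm}\label{TheoremUnion}
The variety $\Gamma$ is Cohen--Macaulay. The locus $\Gamma^{\mathrm{bad}}\subseteq\Gamma$, where $Y$ is non-reduced at some point of $Y\cap Y'$, has codimension at least $2$.
\end{thm}

\begin{proof}
Put $H=H_r\times H_n\times H_m$, and let $\Sigma\subseteq H$ be the locus where $[Y'']=[Y]+[Y']$. Stratify $\Sigma$ by the pairs $(a,b)$ of lengths of $Y$ and $Y'$ at the points of $Y''$. By (B), the strata are irreducible, and each point of $Y''$ contributes to the dimension
$$2(a+b)\ \text{ if } ab=0,\qquad\qquad 2(a+b)-1\ \text{ if } ab>0.$$
So $\dim\Sigma=2m$, and the strata on which $Y\cap Y'\neq\emptyset$ have dimension at most $2m-1$.

Suppose a stratum has a point with $a\geq2$ and $b\geq1$. For a general member, $Y$ and $Y''$ are curvilinear at that point with different tangent lines, so $Y\not\subseteq Y''$. Hence $\Gamma$ meets the stratum in dimension at most $2m-2$. This proves the second assertion.

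For the first, let $W=\fS_r\times\fS_n$ and $\cP'=\cP_r\boxtimes\cP_n$. Pulled back to $H$, both $\cP'^{\vee}$ and $\cP_m$ are vector bundles with $W$-equivariant actions of $P_m$. On $\cP'^\vee\otimes_{\cO_H}\cP_m$, form the Koszul complex of the $2m$ commuting operators
$$x_i\otimes1-1\otimes x_i,\qquad y_i\otimes1-1\otimes y_i,$$
and let $\cQ$ be its subcomplex of $W$-invariants. By (H1), $\cQ$ is a complex of vector bundles of length $2m$.

The homology of the fiber of $\cQ$ at $(Y,Y',Y'')$ is $\Tor^{P_m}_\bullet\big((\cP_Y\otimes\cP_{Y'})^\vee,\cP_{Y''}\big)^W$. This is dual to
$$\Ext^\bullet_{P_m}\big(\cP_{Y''},\cP_Y\otimes\cP_{Y'}\big)^W=\Ext^\bullet_{P_m}\big(\cP_{Y''},\operatorname{Ind}_W^{\fS_m}(\cP_Y\otimes\cP_{Y'})\big)^{\fS_m}.$$
Outside $\Sigma$ these groups vanish, because the two modules have disjoint supports. If $Y\cap Y'=\emptyset$, they vanish unless $Y''=Y\sqcup Y'$, by (H2) and (H3).

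In particular, the homology of $\cQ$ is supported in codimension at least $2m$ in the smooth variety $H$. By the acyclicity lemma \cite[Lemma 20.11]{Eis}, $\cQ$ is a resolution of $\mathcal{H}_0(\cQ)$. This sheaf is therefore Cohen--Macaulay, with support of pure dimension $2m$. No component of the support lies in the locus $Y\cap Y'\neq\emptyset$, which has smaller dimension in $\Sigma$. So the support is contained in $\Gamma$.

The surjection $\cO_H\otimes P_m\to\cP_m$ induces a surjection
$$\cO_H=(\cP'^\vee)^W\longrightarrow\big(\cP'^\vee\otimes_{\cO_H\otimes P_m}\cP_m\big)^W=\mathcal{H}_0(\cQ).$$
Thus $\mathcal{H}_0(\cQ)$ is the structure sheaf of a Cohen--Macaulay subscheme $\Gamma'$ supported in $\Gamma$.

Where $Y$, $Y'$ and $Y''$ are reduced, the Procesi sheaves come from the \'etale covers that order the points, and the trace form identifies $\cP'^\vee$ with $\cP'$. There $\Gamma'$ is the quotient by $W$ of the diagonal in the square of the ordered configuration space. This quotient is the graph of the union map. So $\Gamma'$ is generically reduced with support $\Gamma$. Being Cohen--Macaulay, it is reduced, and $\Gamma'=\Gamma$.
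\end{proof}

Let $\cB,\cB',\cB''$ be the tautological quotients of $\cO_\Gamma[x,y]$, of ranks $r,n,m$, and set
$$\cF=\ker(\cB''\to\cB').$$
This is a vector bundle of rank $r$. It is a $\cB$-module, since this holds on a dense open subset of the reduced scheme $\Gamma$.

Fix $N\geq1$. The total space of $\cF^{\oplus(N+1)}$ carries tautological sections $v,w_1,\dots,w_N$. Let $\cX$ be the open subset where they generate $\cF$ as an $\cO[x,y]$-module. It is irreducible and Cohen--Macaulay. On $\cX$ we define
$$\varphi\colon\cB\to\cF,\quad b\mapsto bv,\qquad\qquad\chi=\det\varphi .$$

\begin{lemma}\label{LemmaDivisor}
Let $\eta$ be a generic point of the divisor $\{\chi=0\}\subset\cX$. Then $\cO_{\cX,\eta}$ is a discrete valuation ring with uniformizer $\chi$. If a coherent sheaf $\cG$ on $\cX$ has length $\mu$ at every such $\eta$, then $\Fitt_0(\cG)\subseteq(\chi^\mu)$.
\end{lemma}

\begin{proof}
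Let $(Y,Y',Y'')\in\Gamma\setminus\Gamma^{\mathrm{bad}}$, and let $F$ be the fiber of $\cF$ there. At every $p\in\AA^2$, the modules $F_p$ and $\cO_{Y,p}$ have the same length. If $p\notin Y'$, then $F_p=\cO_{Y'',p}$ is cyclic. If $p\in Y'$, then $F_p$ has length at most $1$. Hence $F\cong\cO_Y$, and $\chi$ does not vanish identically over this point.

A prime divisor in a vector bundle over $\Gamma$ either dominates $\Gamma$ or is the full preimage of a divisor. Since $\Gamma^{\mathrm{bad}}$ contains no divisor, $\eta$ lies over the generic point of $\Gamma$. There $\cF\cong\cB$ is an \'etale algebra, and $\chi$ is its norm form, which is reduced. This proves the first claim.

The inclusion $\Fitt_0(\cG)\subseteq(\chi^\mu)$ now holds at every $\eta$. As $\cX$ is Cohen--Macaulay, the ideal $(\chi^\mu)$ has no other associated points. So the inclusion holds everywhere.
\end{proof}

\section{Finite modules as arcs}\label{SectionArcs}

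We show that every infinitesimal family of modules at the origin of $\AA^3$ is pulled back from $\cX$.

\begin{prop}\label{PropArc}
Let $R$ be an Artinian local $\CC$-algebra with residue field $\CC$, and put $\Lambda=R[[z]]$. Let $M=S_R^N/K$ be free of rank $d\geq1$ over $R$, with $x,y,z$ acting nilpotently. Then, for suitable $r$ and $n$, there are a morphism $\gamma\colon\operatorname{Spec}\Lambda\to\cX$ and an exact sequence of $\Lambda[x,y]$-modules
$$0\longrightarrow\gamma^*\cB\xrightarrow{\ \gamma^*\varphi\ }\gamma^*\cF\longrightarrow M\longrightarrow0$$
in which $\gamma^*w_1,\dots,\gamma^*w_N$ map to the given generators of $M$.
\end{prop}

\begin{proof}
\emph{The pair.} Choose $e\geq1$ such that $x^e,y^e,z^e$ annihilate $M$. Set
$$C=S_R/(x^e,y^e,z^e),\qquad \fq=(x^e,y^e),\qquad B=\Lambda[x,y]/\fq^d .$$
The algebra $B$ is free over $\Lambda$, of some rank $r$, and defines a $\Lambda$-point $Y$ of $H_r$.

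Dualize a surjection $C^d\to M^\vee$ over $R$. Since $C^\vee\cong C$, we get an $S_R$-linear injection $M\to C^d$ that is split over $R$. The module $\fq^{d-1}/\fq^d$ is free of rank $d$ over $\Lambda[x,y]/\fq$. It gives an $S_R$-linear injection $C^d\to B/z^eB$, also split over $R$.

Let $F\subseteq B$ be the preimage of $M\subseteq B/z^eB$, and let $v=z^e\in F$. Multiplication by $v$ is an injection $B\to F$ with cokernel $M$. Since $B/F$ is $R$-free, $F$ is $R$-flat, and $F\otimes_R\CC$ is a submodule of finite colength in $B\otimes_R\CC$. So $F\otimes_R\CC$ is free of rank $r$ over $\CC[[z]]$. By the fiberwise criterion for flatness, $F$ is free of rank $r$ over $\Lambda$.

\emph{The nested subschemes.} Choose generators $f_0=v,f_1,\dots,f_s$ of $F$ over $\Lambda[x,y]$, with $s\geq1$. We have $z^ef_i=g_if_0$ for some $g_i\in\Lambda[x,y]$. Put $L=ed$, so that $x^L$ and $y^L$ vanish in $B$.

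Let $\psi_0$ be the usual $(s+1)\times s$ Hilbert--Burch matrix of $(x^L,y^L)^s$, with rows indexed by $0,\dots,s$. Its nonzero entries are $\pm x^L$ and $\pm y^L$. With $\mathbf{e}_0,\dots,\mathbf{e}_s$ the standard basis, let $\psi$ be obtained from $\psi_0$ by adding
$$z\,(z^e\mathbf{e}_i-g_i\mathbf{e}_0)$$
to the $i$-th column, for $i=1,\dots,s$. Every column of $\psi$ is a relation among $f_0,\dots,f_s$.

Let $I'\subseteq\Lambda[[x,y]]$ be the ideal of maximal minors of $\psi$. Modulo the maximal ideal of $\Lambda$, the Hilbert--Burch complex of $\psi$ becomes that of $\psi_0$, which is acyclic. By the local criterion for flatness, the complex of $\psi$ is acyclic and $B'=\Lambda[[x,y]]/I'$ is flat over $\Lambda$. By completeness, $B'$ is also finite over $\Lambda$, hence free of some rank $n$.

As $I'\cong\coker\,\psi$, there is a surjection $I'\to F$. Let $I''$ be its kernel. Then $B''=\Lambda[[x,y]]/I''$ is free of rank $r+n$ over $\Lambda$. By Nakayama's lemma, $B'$ and $B''$ are quotients of $\Lambda[x,y]$. They define $\Lambda$-points $Y'$ of $H_n$ and $Y''$ of $H_{r+n}$, and $\ker(B''\to B')=F$.

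\emph{The arc lies in $\Gamma$.} The minor of $\psi$ omitting row $0$ lies in $I'$, and its image in $B$ is $z^{(e+1)s}$. Thus $Y$ and $Y'$ are disjoint over $\Lambda[1/z]$. Since $\fq^dI'\subseteq I''$, the algebra $B''[1/z]$ is a quotient of $B[1/z]\times B'[1/z]$. The ranks agree, so $Y''=Y\sqcup Y'$ over $\Lambda[1/z]$.

The ideal of $\Gamma$ therefore pulls back to zero in $\Lambda[1/z]$. Because $z$ is a non-zero-divisor, it pulls back to zero in $\Lambda$. So $(Y,Y',Y'')$ is a $\Lambda$-point of $\Gamma$, even though $\Lambda$ may be non-reduced.

Finally, lift the generators of $M$ to $w_1,\dots,w_N\in F$. Together with $v$ they generate $F$, and they define $\gamma$.
\end{proof}

\begin{thm}\label{MainTheorem}
Let $R$ be a commutative $\QQ$-algebra, and let $M=S_R^N/K$ be free of rank $d$ over $R$. Then:
\begin{enumerate}
\item $\Fitt^R_{(N+2)d-1}(K\otimes_{S_R}M^\vee)=0$;
\item $\Fitt^R_{d-1}(M\otimes_{S_R}M^\vee)=0$;
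\item the map $\bigwedge^{d+1}_RS_R\to\bigwedge^{d+1}_R\End_R(M)$ is zero.
\end{enumerate}
In particular, $\Fitt_{(N+2)d-1}(\Omega_{\Quot^N_d})=0$.
\end{thm}

\begin{proof}
Let $u_1,\dots,u_N$ be the given generators of $M$. Consider the modules
$$G_1=K\otimes_{S_R}M^\vee,\qquad G_2=M\otimes_{S_R}M^\vee,\qquad G_3=M^N/S_R\cdot(u_1,\dots,u_N),$$
and put $(\mu_1,\mu_2,\mu_3)=(N+2,\,1,\,N-1)$. We prove that
\begin{equation}\label{EqClaim}
\Fitt^R_{\mu_id-1}(G_i)=0\qquad(i=1,2,3).
\end{equation}
For $i=3$, this says that the minors of size $d+1$ of $S_R\to M^N$ vanish. Taking an $R$-basis of $M$ as the system of generators then gives (3).

The $G_i$ commute with base change in $R$. So it suffices to treat the universal quotient on $\Quot^N_d$, and we may extend scalars from $\QQ$ to $\CC$. By Krull's intersection theorem, we may further assume that $R$ is an Artinian local $\CC$-algebra with residue field $\CC$.

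Now $M$ is the direct sum of its localizations at finitely many points of $\AA^3$, and the $G_i$ decompose accordingly. By \eqref{EqSum} and a translation, we may assume that $M$ is supported at the origin. Let $\gamma\colon\operatorname{Spec}\Lambda\to\cX$ be given by Proposition \ref{PropArc}.

On $\cX$, consider the $\cO[x,y]$-modules
$$\cM=\coker\,\varphi,\qquad\cM^\dagger=\coker(\varphi^\vee\colon\cF^\vee\to\cB^\vee),\qquad\cK=\ker\big(\cB\oplus\cO[x,y]^N\to\cF\big),$$
where the last map is the surjection given by $v,w_1,\dots,w_N$. Define coherent sheaves
$$\cG_1=\cK\otimes_{\cO[x,y]}\cM^\dagger,\qquad\cG_2=\cM\otimes_{\cO[x,y]}\cM^\dagger,\qquad\cG_3=\cM^N/\cO[x,y]\cdot(w_1,\dots,w_N).$$
All of these commute with arbitrary base change. For $\cK$, this holds because $\cF$ is locally free.

By Proposition \ref{PropArc}, we have $\gamma^*\cM=M$ and $\gamma^*\cK=\ker(\Lambda[x,y]^N\to M)$. Moreover,
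$$\gamma^*\cM^\dagger=\Ext^1_\Lambda(M,\Lambda)\cong M^\vee .$$
The last isomorphism is $S_R$-linear. It comes from the resolution
\begin{equation}\label{EqRes}
0\to\Lambda\otimes_RM\xrightarrow{\ z\otimes1-1\otimes z\ }\Lambda\otimes_RM\to M\to0.
\end{equation}
Hence $\gamma^*\cG_i=G_i$ for $i=1,2,3$.

Let $\eta$ be a generic point of $\{\chi=0\}$, with residue field $\kappa$. By Lemma \ref{LemmaDivisor}, $\cM_\eta$ and $\cM^\dagger_\eta$ have length one. As modules over $T=\cO_{\cX,\eta}[x,y]$, both are isomorphic to $T/\mathfrak{p}=\kappa$, for the same maximal ideal $\mathfrak{p}$. The local ring $T_{\mathfrak p}$ is regular of dimension $3$. The sequence $0\to\cK_\eta\to T^N\to\kappa\to0$ gives
$$\dim_\kappa(\cK_\eta\otimes_T\kappa)=(N-1)+\dim_\kappa\Tor_1^T(\kappa,\kappa)=N+2 .$$
The lengths of $\cG_2$ and $\cG_3$ at $\eta$ are $1$ and $N-1$. By Lemma \ref{LemmaDivisor},
$$\Fitt_0(\cG_i)\subseteq(\chi^{\mu_i})\qquad\text{on }\cX .$$

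Let $q\in R[z]$ be the characteristic polynomial of $z$ on $M$. It is monic of degree $d$, with nilpotent lower coefficients. Computing $\Fitt_0^\Lambda(M)$ from Proposition \ref{PropArc} and from \eqref{EqRes} shows that $(\gamma^*\chi)=(q)$. Pulling back along $\gamma$, we obtain
$$\Fitt^\Lambda_0(G_i)\subseteq(q^{\mu_i}).$$
Lemma \ref{LemmaMonic} now gives \eqref{EqClaim}.
\end{proof}

\section{Dimensions of components and rigidity}\label{SectionApplications}

\begin{cor}\label{CorLci}
Let $\cC$ be an irreducible component of $\Quot^N_d$. If $\Quot^N_d$ is a local complete intersection at a general point of $\cC$, then $\dim\cC\geq(N+2)d$. In particular, such a component of $\Hilb_d(\AA^3)$ has dimension at least $3d$, and such a component of $\Comm_d$ has dimension at least $d^2+2d$.
\end{cor}

\begin{proof}
We have $\Fitt_{\dim\cC}(\Omega)\neq0$ by Lemma \ref{LemmaJacobian}, while $\Fitt_{(N+2)d-1}(\Omega)=0$ by Theorem \ref{MainTheorem}.
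\end{proof}

We now show that a graded module without moduli would lie on a component of this kind. Let $\mathbf{M}=(M_1,M_2,M_3)\in\Comm_d(\CC)$, and let $A=\CC[M_1,M_2,M_3]\subseteq\gl_d$. We denote by $O(\mathbf{M})\subseteq\Comm_d$ the set of all conjugates of all triples of generators of the algebra $A$. We call $\mathbf{M}$ \emph{positively graded} if $\CC^d$ has a grading for which each $M_i$ is homogeneous of some degree $\omega_i>0$.

\begin{thm}\label{TheoremRigid}
If $d\geq2$ and $\mathbf{M}$ is positively graded, then $O(\mathbf{M})$ is not dense in any irreducible component of $\Comm_d$.
\end{thm}

\begin{proof}
\emph{The dimension of $O(\mathbf{M})$.} Let $U\subseteq A^3$ be the open set of generating triples. Then $O(\mathbf{M})$ is the image of the conjugation map $\mathrm{GL}_d\times U\to\gl_d^3$. At every point, the kernel of the differential is isomorphic to
$$\mathfrak{n}=\{\xi\in\gl_d:[\xi,A]\subseteq A\}.$$
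The image of the differential at $(1,\mathbf{M})$ is
$$V=\big\{([\xi,M_1],[\xi,M_2],[\xi,M_3]):\xi\in\gl_d\big\}+A^3 .$$
So $O(\mathbf{M})$ is irreducible, and
$$\dim O(\mathbf{M})=\dim V=d^2+3\dim A-\dim\mathfrak{n}.$$

Apply Theorem \ref{MainTheorem} with $R=\CC$ to the module $M$ defined by $\mathbf{M}$. Part (3) gives $\dim A\leq d$. The centralizer of $A$ is dual to $M\otimes_{S_\CC}M^\vee$, so it has dimension at least $d$ by part (2).

Let $E\in\gl_d$ be the grading operator, so that $[E,M_i]=\omega_iM_i$. If some $M_i$ is nonzero, then $E$ lies in $\mathfrak{n}$ but not in the centralizer, and $\dim\mathfrak{n}\geq d+1$. If all $M_i$ vanish, then $\dim V=3$. In both cases
\begin{equation}\label{EqSmall}
\dim O(\mathbf{M})<d^2+2d .
\end{equation}

\emph{The number of equations.} Let $X_1,X_2,X_3$ be the generic matrices, and put
$$\kappa_1=[X_2,X_3],\qquad\kappa_2=[X_3,X_1],\qquad\kappa_3=[X_1,X_2].$$
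In the local ring of $\gl_d^3$ at $\mathbf{M}$, with maximal ideal $\mathfrak{m}$, their entries generate the ideal $J$ of $\Comm_d$. The linear map
$$\lambda\colon\gl_d^3\to J/\mathfrak{m}J,\qquad(a_1,a_2,a_3)\mapsto\sum_i\tr(a_i\kappa_i)$$
is surjective. If the $a_i$ are matrices of functions, the class of $\sum_i\tr(a_i\kappa_i)$ depends only on their values at $\mathbf{M}$. We claim that $\lambda(V)=0$.

First, the Jacobi identity gives
$$\sum_i\tr([\xi,X_i]\kappa_i)=\tr\Big(\xi\sum_i[X_i,\kappa_i]\Big)=0 .$$
Hence $\lambda$ kills all triples $([\xi,M_i])_i$.

Next, let $h$ be a word in $X_1,X_2,X_3$. Expand the identity $\tr[h,X_3]=0$ by the Leibniz rule and use the cyclicity of the trace. Since the $M_i$ commute, we get
$$\lambda\big(\partial_2h(\mathbf{M}),\,-\partial_1h(\mathbf{M}),\,0\big)=0,$$
where $h$ is now read as a commutative monomial. The same holds after cyclic permutation of the indices. By the Poincar\'e lemma, these vector fields span the divergence-free polynomial vector fields $\theta$ on $\AA^3$. So $\lambda(\theta(\mathbf{M}))=0$ for all such $\theta$.

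Finally, let $\varepsilon=(\omega_1x,\omega_2y,\omega_3z)$ be the Euler field. For a weighted homogeneous polynomial $\rho$,
$$\operatorname{div}(\rho\,\varepsilon)=(\omega_1+\omega_2+\omega_3+\deg\rho)\,\rho .$$
The weights are positive, so every polynomial vector field is the sum of a divergence-free one and a polynomial multiple $\rho\,\varepsilon$. The value of $\rho\,\varepsilon$ at $\mathbf{M}$ is $([\rho(\mathbf{M})E,M_i])_i$, which $\lambda$ kills. Thus $\lambda(A^3)=0$, and the claim follows.

By Nakayama's lemma, $\Comm_d$ is cut out near $\mathbf{M}$ by $3d^2-\dim V$ equations.

\emph{Conclusion.} Suppose that the closure $\cC$ of $O(\mathbf{M})$ is a component. It passes through $\mathbf{M}$ and has codimension exactly $3d^2-\dim V$ in $\gl_d^3$. Hence $\Comm_d$ is a local complete intersection, possibly non-reduced, at a general point of $\cC$. Corollary \ref{CorLci} gives $\dim\cC\geq d^2+2d$, contradicting \eqref{EqSmall}.
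\end{proof}

\begin{cor}\label{CorRigid}
Let $I\subset\CC[x,y,z]$ be an ideal of finite colength $d\geq2$, homogeneous for some positive weights. Then $A=\CC[x,y,z]/I$ is not geometrically rigid. There is a flat family over a smooth connected curve with special fiber $A$ and general fiber not isomorphic to $A$.
\end{cor}

\begin{proof}
Let $\mathbf{M}$ be the triple of multiplications by $x,y,z$ on $A$. The pairs consisting of a commuting triple and a cyclic vector form an open subscheme of $\Comm_d\times\CC^d$, which is a $\mathrm{GL}_d$-torsor over $\Hilb_d(\AA^3)$. In this torsor, the preimage of the locus of subschemes isomorphic to $\operatorname{Spec}A$ is the preimage of $O(\mathbf{M})$.

By Theorem \ref{TheoremRigid}, the closure of this locus is a proper subvariety of some component of the Hilbert scheme. Take the normalization of a curve in that component joining $I$ to a point outside the subvariety.
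\end{proof}

\section{Questions}

Theorem \ref{MainTheorem} holds on every component. What keeps us from solving Problem \ref{ProblemSmall} is Lemma \ref{LemmaJacobian}, which fails without the complete intersection hypothesis. Already for $\CC[u,v]/(u,v)^2$, the ideal $\Fitt_0(\Omega)$ is zero.

\begin{question}
Does Corollary \ref{CorLci} hold for all components?
\end{question}

The grading in Theorem \ref{TheoremRigid} serves to replace arbitrary vector fields by divergence-free ones. Without it, we cannot bound the number of equations.

\begin{question}
Does Corollary \ref{CorRigid} hold for local algebras without a positive grading?
\end{question}

Characteristic zero enters Theorem \ref{MainTheorem} through the invariants of symmetric groups in Section \ref{SectionUnion}.

\begin{question}
Do the identities of Theorem \ref{MainTheorem} hold over $\mathbb{Z}$?
\end{question}

\end{document}
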